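\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{example}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Sus}{\Sigma^\infty_+}
\newcommand{\Om}{\Omega^\infty}
\newcommand{\hq}{/\!\!/}
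\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Stable splittings and characteristic classes of Hamiltonian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $BPU(r)$ is a stable retract of $B\Ham(\CP^{r-1})$, compatibly with the Dixmier--Douady class. Hence every characteristic class of projective bundles, in any twisted or untwisted cohomology theory, extends to Hamiltonian fibrations. This strengthens the K-theoretic theorem of Savelyev and Shelukhin, and answers their retraction question in the stable category. We also determine exactly when a projectivization is trivial as a Hamiltonian fibration. Finally, for every coadjoint orbit $M$ on which a compact semisimple group $G$ acts with finite kernel, we show that $H^*(B\Ham(M))\to H^*(BG)$ is onto once the order of the Weyl group is inverted. This proves a conjecture of Reznikov.
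\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

A Hamiltonian fibration is a fiber bundle with symplectic fiber $M$ and structure group $\Ham(M)$. Every Hamiltonian action of a compact connected Lie group $G$ on $M$ turns principal $G$-bundles into Hamiltonian fibrations, and one would like to know how much is forgotten in the process.

The first case to consider is the action of $PU(r)$ on $\CP^{r-1}$, where $r\geq 2$ throughout. Let $\cQ(r)$ be the automorphism group of the standard prequantization of $\CP^{r-1}$. There are natural maps
\[
k: BPU(r)\to B\Ham(\CP^{r-1}),\qquad e: BU(r)\to B\cQ(r).
\]
Reznikov \cite{Rez} showed that $k$ is surjective on real cohomology. Using the family index of $Spin^c$-Dirac operators, Savelyev and Shelukhin proved the following.

\begin{thm}[{\cite[Theorems 1.2--1.4]{SS}}]\label{thm:SS}
The map $BU(r)\to BU$ factors up to homotopy through $e$, and $e$ is surjective on complex K-theory. If $E$ is a complex vector bundle and no twist $E\otimes U$ by a line bundle is stably trivial, then $\bP(E)$ is a non-trivial Hamiltonian fibration.
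\end{thm}

They asked whether $e$ has a left homotopy inverse \cite[Question 1]{SS}. They also asked for a version of their results covering projective bundles with non-zero Dixmier--Douady class, that is, those which do not come from vector bundles \cite[Remark 6.2]{SS}. Our main theorem answers the first question after stabilization, and includes all Dixmier--Douady classes. Write $\cA(M)$ for the identity component of the monoid of self-homotopy equivalences of $M$.

\begin{thm}\label{thm:main}
The map of spectra $\Sus BPU(r)\to \Sus B\cA(\CP^{r-1})$ has a left homotopy inverse. So do the maps
\[
\Sus k:\Sus BPU(r)\to\Sus B\Ham(\CP^{r-1}),\qquad \Sus e:\Sus BU(r)\to \Sus B\cQ(r).
\]
Moreover, the Dixmier--Douady map $BPU(r)\to K(\Z,3)$ extends over $B\cA(\CP^{r-1})$, and the first two left inverses exist fiberwise over $K(\Z,3)$.
\end{thm}

\begin{cor}\label{cor:main}
For every cohomology theory $h$, the maps
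\[
k^*:h^*(B\Ham(\CP^{r-1}))\to h^*(BPU(r)),\qquad e^*:h^*(B\cQ(r))\to h^*(BU(r))
\]
are split surjections of graded groups. For $k^*$ this remains true if $h$ is twisted by the Dixmier--Douady class.
\end{cor}

Theorem \ref{thm:main} contains the first assertion of Theorem \ref{thm:SS}, since $BU$ is an infinite loop space. Corollary \ref{cor:main} shows that all of $H^*(BPU(r);\Z)$, including its torsion, consists of Hamiltonian characteristic classes. It also shows that the twisted K-theory class of the tautological twisted vector bundle on $BPU(r)$ extends to $B\Ham(\CP^{r-1})$.

The idea of the proof is as follows. A fibration with fiber $X\simeq\CP^{r-1}$ carries a twisted line bundle $\ell$. We give a meaning to the ``characteristic polynomial'' $\prod_{x\in X}(1+\ell_x t)$, in which the product is weighted by the Euler characteristic and multiplication of lines is direct sum. For $X=\bP(L_1\oplus\dots\oplus L_r)$ it equals $\prod_i(1+L_it)$. Its coefficient of $t^r$ gives the retraction. This uses only the fiber homotopy type, and in that generality stabilization is necessary.

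\begin{prop}\label{prop:sharp}
For $r\geq3$ and any prime $p>r$, the map $BPU(r)\to B\cA(\CP^{r-1})$ is not injective on $\pi_{4p-2}$. In particular it has no left homotopy inverse.
\end{prop}

The symplectic structure does carry unstable information. The next result replaces the sufficient condition in Theorem \ref{thm:SS} by an exact one, and also compares two non-trivial bundles.

\begin{thm}\label{thm:unstable}
Let $P,P'$ be principal $PU(r)$-bundles over a paracompact space $B$ whose associated Hamiltonian $\CP^{r-1}$-fibrations are isomorphic.
\begin{enumerate}
\item If these fibrations have a section, then $P\cong P'$. In particular, $\bP(E)$ is a trivial Hamiltonian fibration if and only if $E\cong U^{\oplus r}$ for a line bundle $U$.
\item If $B$ is a finite complex, then the classifying maps of $P$ and $P'$ become homotopic in the localization $BPU(r)[1/r!]$.
\end{enumerate}
\end{thm}

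Reznikov conjectured that his theorem holds for other coadjoint orbits as well; see \cite{Rez} and the account in \cite[Section 1]{Ke}. We prove this for all of them, again by taking a trace along the fiber.

\begin{thm}\label{thm:orbits}
Let $G$ be a compact connected semisimple Lie group with Weyl group $W$, and let $M$ be a coadjoint orbit on which $G$ acts with finite kernel. Put $\Lambda=\Z[1/|W|]$. Then
\[
H^*(B\cA(M);\Lambda)\to H^*(BG;\Lambda)
\]
is surjective. Consequently $H^*(B\Ham(M);\Lambda)\to H^*(BG;\Lambda)$ is surjective, and $\pi_*(G)\otimes\Q\to\pi_*(\Ham(M))\otimes\Q$ is injective.
\end{thm}

The statement is false in general with integer coefficients; see Example \ref{ex:sp}. We do not settle the unstable form of \cite[Question 1]{SS}, which remains open for $r\geq4$.

\medskip

{\bf Earlier work.} Recovering a vector bundle from the transfer of the tautological line bundle on its projectivization goes back to Segal \cite{Seg1} and Becker \cite{Bec}. Our exponential is a form of Segal's total operation in stable cohomotopy \cite{Seg2}. The assertion about $e$ in Theorem \ref{thm:main} can also be obtained by combining Theorem \ref{thm:SS} with Snaith's stable splitting of $BU$ \cite{Sn}. The assertions about $PU(r)$ and $\cA(\CP^{r-1})$ appear to be new. Snaith's filtration of $BU$ is not compatible with tensoring by line bundles, so it does not apply to them directly.

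Part (1) of Theorem \ref{thm:unstable} is a simple fiberwise form of the frame argument of Casals and Sp\'a\v{c}il \cite{CS}, which already covers bundles over spheres.

With real coefficients, Theorem \ref{thm:orbits} was known for the orbits of $SU(n)$ by K\k{e}dra and McDuff \cite{KM}, for generic orbits by Gal, K\k{e}dra and Tralle \cite{GKT,Ke}, and in degree four for all orbits \cite{Ke}. These papers use fiber integrals, of which our trace is a variant. Kuribayashi \cite{Ku} studied the rational homotopy question for $\cA(M)$. For a general orbit $G/L$, Chow \cite{Ch} bounded the dimension of the kernel on rational homotopy by the semisimple rank of $L$. Theorem \ref{thm:orbits} says that this kernel is zero.

\medskip

{\bf Organization of the paper.} Section \ref{sect:prelim} sets up the transfer and twisted Grassmannians. Section \ref{sect:char} constructs the characteristic polynomial, and Section \ref{sect:main} deduces Theorem \ref{thm:main}. Section \ref{sect:examples} proves Theorem \ref{thm:unstable} and Proposition \ref{prop:sharp}, and gives examples. Section \ref{sect:orbits}, which is independent of the others, proves Theorem \ref{thm:orbits}. Section \ref{sect:discussion} describes what is left open.

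\section{Preliminaries}\label{sect:prelim}

Diffeomorphism groups carry the $C^\infty$-topology. The group $\cQ(r)$ is the identity component of the group of connection-preserving unitary automorphisms of $\mathcal O(1)\to\CP^{r-1}$, not necessarily covering the identity. It is a central extension of $\Ham(\CP^{r-1})$ by $S^1$, and it contains $U(r)$.

\subsection{Local systems and the transfer}

We work in the $\infty$-categories of spaces and of spectra \cite{Lu}. A \emph{local system} on a space $B$ is a functor on $B$ with values in one of them. Local systems of spaces are the same as fibrations over $B$, the total space being the colimit. A map $\delta:Y\to B$ thus has a local system $Y_\bullet$ of homotopy fibers. For a local system of spectra $F$ on $B$, adjunction identifies the space of sections of $\delta^*\Om F$ as
\begin{equation}\label{eq:adj}
\Gamma(Y;\delta^*\Om F)\simeq \Map(Y_\bullet,\Om F)\simeq\Map(\Sus Y_\bullet,F).
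\end{equation}
The homotopy classes of maps $\Sus Y_\bullet\to\Sigma^nF$ form the $n$-th twisted cohomology group of $Y$ with coefficients in $F$.

Let $X$ be a local system on $B$ whose values are homotopy equivalent to finite complexes. Then $\Sus X$ is dualizable, and the trace of the diagonal is a section
\[
t_X\in\Gamma(B;\Om\Sus X),
\]
compatible with pullback. On total spaces it induces the Becker--Gottlieb transfer \cite{BG}; see also \cite[Chapter 15]{MS}. We need one classical computation.

\begin{lma}\label{lma:transfer}
Let $L_1,\dots,L_r$ be line bundles over a closed manifold $Z$, and $V=\bigoplus L_i$. The transfer $\Sus Z\to\Sus\bP(V)$ is the sum of the $r$ maps induced by the sections $\bP(L_i)$.
\end{lma}

\begin{proof}
We use the vector field formula for the transfer \cite[Section 2]{BM}. It says that, given a vertical vector field with non-degenerate zeros along disjoint sections, the transfer is the sum of these sections weighted by their local indices. The local index is the class in the stable cohomotopy of $Z$ defined by the linearization of the field.

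Take the generator of a circle action with distinct weights on the $L_i$. It vanishes exactly on the sections $\bP(L_i)$. Along $\bP(L_i)$ its linearization multiplies each summand of $\bigoplus_{j\neq i}\mathrm{Hom}(L_i,L_j)$ by a non-zero complex constant. This automorphism is homotopic to the identity, so every local index is $1$.
\end{proof}

\subsection{Twisted Grassmannians}

Fix a separable infinite-dimensional Hilbert space $\cH$. By Kuiper's theorem $U(\cH)$ is contractible, so $\cK=BPU(\cH)$ is a $K(\Z,3)$. A $PU(\cH)$-space $Y$ defines a local system on $\cK$, with total space the homotopy quotient $Y\hq PU(\cH)$.

Let $\cV^m\simeq BU(m)$ be the Grassmannian of $m$-planes in $\cH\otimes\C^\infty=\bigcup_n\cH\otimes\C^n$. The group $PU(\cH)$ acts on it through the first factor. The complex linear isometries operad acts on $\cV=\bigsqcup_{m\geq0}\cV^m$ through the second factor: an isometry $g:(\C^\infty)^{n}\to\C^\infty$ sends $(V_1,\dots,V_n)$ to $(1\otimes g)(V_1\oplus\dots\oplus V_n)$. The two actions commute. Hence $\cV$ is a local system of graded $E_\infty$-monoids on $\cK$, with product the direct sum.

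\begin{lma}\label{lma:grass}
For $m\geq1$ we have $\cV^m\hq PU(\cH)\simeq BPU(m)$, and the homotopy quotient of the tautological projective bundle is the universal projective bundle. In particular $\cV^1\hq PU(\cH)$ is contractible.
\end{lma}

\begin{proof}
Let $St_m$ be the contractible space of orthonormal $m$-frames in $\cH\otimes\C^\infty$. The group $U(\cH)$ acts freely on $EPU(\cH)\times St_m$. The quotient is a model of $BU(\cH)$, hence contractible. It is also a principal $PU(m)$-bundle over $\cV^m\hq PU(\cH)$, whose associated $\CP^{m-1}$-bundle is the one in the statement.
\end{proof}

We use this model of $BPU(r)$ from now on. The projection $BPU(r)\to\cK$ has fiber $BU(r)$, and represents the Dixmier--Douady class for a suitable choice of sign.

\section{The characteristic polynomial of a fibration}\label{sect:char}

Write $\cA=\cA(\CP^{r-1})$, and let $X$ be the universal local system on $B\cA$, with fiber $\CP^{r-1}$.

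\subsection{The twisted line bundle}

The first Chern classes of the tautological line bundles are preferred generators of $H^2(\CP^{r-1};\Z)$ and $H^2(\cV^1;\Z)$. As $B\cA$ and $\cK$ are simply connected, they determine preferred generators for all fibers $X_b$ and $\cV^1_\gamma$. Let $\mathcal B$ be the space of triples
\[
b\in B\cA,\qquad \gamma\in\cK,\qquad \ell:X_b\to\cV^1_\gamma,
\]
where $\ell$ respects the preferred generators.

\begin{lma}\label{lma:twist}
The projection $\mathcal B\to B\cA$ is an equivalence.
\end{lma}

\begin{proof}
Its fiber is $\Map(\CP^{r-1},\cV^1)_1\hq PU(\cH)$, where the subscript denotes the preferred component. Since $\cV^1$ is a $K(\Z,2)$ and $\CP^{r-1}$ is simply connected, evaluation at a point is an equivalence from this component to $\cV^1$. It is $PU(\cH)$-equivariant, so the fiber is contractible by Lemma \ref{lma:grass}.
\end{proof}

We identify $\mathcal B$ with $B\cA$. This gives a map $\delta:B\cA\to\cK$ and a map of local systems $\ell:X\to\delta^*\cV^1$. The lines in an $r$-plane $V\in\cV^r$ form a subspace $\bP(V)\subset\cV^1$, and this inclusion is compatible with the action of $PU(\cH)$. By Lemma \ref{lma:grass}, these inclusions make the natural map $BPU(r)\to B\cA$ into a map over $\cK$. We denote the resulting map of local systems on $\cK$ by
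\[
\kappa:\cV^r\to (B\cA)_\bullet .
\]

\subsection{The exponential}

Collapse the ideal $\bigsqcup_{m>r}\cV^m$ of $\cV$ to a base point. The result is an $E_\infty$-monoid in based spaces under smash product, still with an action of $PU(\cH)$. Its suspension spectrum
\[
R=\bigvee_{m=0}^r\Sus\cV^m
\]
is a local system of $E_\infty$-ring spectra on $\cK$. In each fiber $\pi_0R=\Z[t]/(t^{r+1})$, where $t$ is the class of a line.

Recall that for an $E_\infty$-ring $R$ the union $GL_1R\subset\Om R$ of the invertible components is the infinite loop space of a spectrum $gl_1R$. This is functorial in $R$, and the group law on $[Z,GL_1R]=R^0(Z)^\times$ is multiplication \cite{May,ABGHR}.

Let $\iota:\cV^1\to\Om R$ be adjoint to the inclusion of the summand $\Sus\cV^1$. Adding the unit of $R$ gives a map of local systems $1+\iota:\cV^1\to\Om R$. It takes values in $GL_1R$, because $1+t$ is invertible. Its adjoint is a map $\Sus\cV^1\to gl_1R$, and applying $\Om$ we get
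\[
\exp:\Om\Sus\cV^1\to GL_1R\subset\Om R .
\]
Let $\theta:\Om\Sus\cV^1\to\Om\Sus\cV^r$ be $\exp$ followed by the projection to the top summand. All these are maps of local systems on $\cK$.

The next lemma concerns the fiber over the base point of $\cK$. For $f:Z\to\cV^m$ write $[f]\in[Z,\Om\Sus\cV^m]$ for its stable class.

\begin{lma}\label{lma:exp}
For any maps $\ell_1,\dots,\ell_r:Z\to\cV^1$ we have $\theta([\ell_1]+\dots+[\ell_r])=[\ell_1\oplus\dots\oplus\ell_r]$.
\end{lma}

\begin{proof}
By construction $\exp$ takes sums to products and $\exp[\ell_i]=1+[\ell_i]$. So $\exp(\sum[\ell_i])=\prod(1+[\ell_i])$ in the graded ring $R^0(Z)$. The component of degree $r$ is $[\ell_1]\cdots[\ell_r]=[\ell_1\oplus\dots\oplus\ell_r]$.
\end{proof}

\begin{df}
The \emph{characteristic polynomial} of the universal fibration is the section $\exp(\ell_*t_X)$ of $\delta^*\Om R$ over $B\cA$. Its top coefficient $\theta(\ell_*t_X)$ corresponds under \eqref{eq:adj} to a map of local systems on $\cK$, which we denote by
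\[
\rho:\Sus(B\cA)_\bullet\to\Sus\cV^r .
\]
\end{df}

\section{Application to $B\Ham(\CP^{r-1})$}\label{sect:main}

\begin{prop}\label{prop:equiv}
The map $\varphi=\rho\circ\Sus\kappa$ is a self-equivalence of the local system $\Sus\cV^r$.
\end{prop}

\begin{proof}
Since $\cK$ is connected, it suffices to check this over the base point. There $\varphi$ is a self-map of $\Sus BU(r)$. By naturality of the transfer, it is adjoint to $\theta(\ell_*t_{\bP(V)})$. Here $V$ is the tautological bundle over $\cV^r$, and $\ell:\bP(V)\to\cV^1$ classifies the tautological line bundle.

Let $Z=(\CP^N)^r$. Let $\ell_i:Z\to\cV^1$ classify the tautological line bundle of the $i$-th factor, and put $\sigma_N=\ell_1\oplus\dots\oplus\ell_r:Z\to\cV^r$. By Lemma \ref{lma:transfer}, the pullback of $\ell_*t_{\bP(V)}$ along $\sigma_N$ is $\sum_i[\ell_i]$. Lemma \ref{lma:exp} then gives
\[
\varphi\circ\Sus\sigma_N\simeq\Sus\sigma_N .
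\]
Every class in $H_*(BU(r);\Z)$ lies in the image of $(\sigma_N)_*$ for large $N$. Hence $\varphi$ is the identity on integral homology. A homology isomorphism of connective spectra is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:equiv}, $\varphi^{-1}\rho$ is a left inverse to $\Sus\kappa$ as a map of local systems on $\cK$. The functor $\Sus$ commutes with colimits. Taking the colimit over $\cK$ therefore gives a left inverse to $\Sus BPU(r)\to\Sus B\cA$. The map $BPU(r)\to B\cA$ factors through $k$, so composing with $B\Ham(\CP^{r-1})\to B\cA$ gives a left inverse to $\Sus k$, again fiberwise over $\cK$.

The universal Hamiltonian fibration pulled back to $B\cQ(r)$ carries the dual of the prequantum line bundle, which restricts to $\mathcal O(-1)$ on each fiber. These data define a map from $B\cQ(r)$ to the fiber of $\delta:\mathcal B\to\cK$ over the base point. Their pullback by $e$ is $\bP(V)$ with its tautological line bundle. So the composite of this map with $e$ is $\kappa$ at the base point, and $\varphi^{-1}\rho$ yields a left inverse to $\Sus e$.
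\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
A theory twisted by classes in $H^3(-;\Z)$ is a local system of spectra $F$ on $\cK$, and an untwisted theory is a constant one. Apply $\Map(-,\Sigma^nF)$ to the retractions above.
\end{proof}

\section{Examples of non-trivial fibrations}\label{sect:examples}

\subsection{The vertical tangent bundle}

Let $\pi:\mathbf M\to B$ and $\pi':\mathbf M'\to B$ be the fibrations associated to $P$ and $P'$ in Theorem \ref{thm:unstable}. Let $\phi:\mathbf M\to\mathbf M'$ be an isomorphism over $B$.

\begin{lma}\label{lma:frames}
The principal $PU(r)$-bundles $\pi^*P$ and $\pi^*P'$ over $\mathbf M$ are isomorphic.
\end{lma}

\begin{proof}
The isotropy representation identifies the stabilizer in $PU(r)$ of a point of $\CP^{r-1}$ with $U(r-1)$. Thus $P\to\mathbf M=P/U(r-1)$ is the unitary frame bundle of the vertical tangent bundle $T^{v}\mathbf M$. The bundle $\pi^*P$ is obtained from it by extending the structure group to $PU(r)$. The same holds for $P'$.

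The vertical derivative of $\phi$ is an isomorphism $T^v\mathbf M\cong\phi^*T^v\mathbf M'$ of symplectic vector bundles. So these bundles are also isomorphic as Hermitian bundles, and $\pi^*P\cong\phi^*\pi'^*P'=\pi^*P'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unstable}]
For (1), pull back the isomorphism of Lemma \ref{lma:frames} along a section. A trivial fibration has a section. So if $\bP(E)$ is trivial as a Hamiltonian fibration, it is trivial as a $PU(r)$-bundle. The latter is equivalent to $E\cong U^{\oplus r}$ for some line bundle $U$.

For (2) we may assume that $B$ is connected. Put $\Lambda=\Z[1/r!]$. Let $Y$ be a Postnikov section of $BPU(r)[1/r!]$ of height greater than $\dim B$. It is enough to show that the two maps $f,f':B\to Y$ are homotopic.

Let $T\subset PU(r)$ be a maximal torus, $N$ its normalizer, and $W=N/T$, a group of order $r!$. The cohomology $H^*(PU(r)/T;\Lambda)$ is torsion free and is rationally the regular representation of $W$. Taking invariants shows that $PU(r)/N$ is $\Lambda$-acyclic. Hence $P/N\to B$ is a $\Lambda$-homology equivalence. As $Y$ is simply connected and $\Lambda$-local, $[B,Y]\to[P/N,Y]$ is bijective. Also $P/T\to P/N$ is a $W$-covering, so
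\[
\Map(P/N,Y)\simeq\Map(P/T,Y)^{hW}.
\]

The projection $P/T\to B$ factors through $\mathbf M$. By Lemma \ref{lma:frames}, the pullbacks of $f$ and $f'$ to $P/T$ lie in one component $Z$ of $\Map(P/T,Y)$. It remains to show that $Z^{hW}$, which is non-empty, is connected.

The space $Z$ has finitely many non-zero homotopy groups. It is nilpotent and $\Lambda$-local, because $P/T$ has the homotopy type of a finite complex \cite[Chapter II]{HMR}. The obstructions to joining two homotopy fixed points lie in the non-abelian set $H^1(W;\pi_1Z)$ and in the groups $H^j(W;\pi_jZ)$ for $j\geq2$. These groups vanish since $|W|$ is invertible in $\Lambda$. The set is trivial for the same reason, by induction along the upper central series of $\pi_1Z$, whose quotients are $\Lambda$-modules.
\end{proof}

\begin{example}
For even $r$, Hu \cite{Hu} showed that $\CP^{r+1}$ carries a non-trivial rank $r$ bundle $E$ with vanishing Chern classes. It is stably trivial, so Theorem \ref{thm:SS} does not apply to it. If $E\cong U^{\oplus r}$, then $c_1(U)=0$ and $E$ would be trivial. Hence $\bP(E)$ is a non-trivial Hamiltonian fibration.
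\end{example}

\subsection{Fiber homotopy trivial examples}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
We use the following computation \cite[Chapter XIII]{To}. Let $p$ be an odd prime, $m\geq1$, and let $s$ be even with $0<s<2p(p-1)-2$. Then the $p$-primary part of $\pi_{2m+1+s}(S^{2m+1})$ is $\Z/p$ if $s=2i(p-1)-2$ for some $i>m$, and is zero otherwise.

Taking $m=1$ and $i=2$ shows that $\pi_{4p-3}(S^3)$ contains $\Z/p$. For $p\geq r$ the group $SU(r)$ is $p$-locally equivalent to $S^3\times S^5\times\dots\times S^{2r-1}$ \cite{Se}. So $\pi_{4p-3}(PU(r))$ contains $\Z/p$.

Now restrict self-maps of $\CP^{r-1}$ to its successive skeleta. This filters $\pi_{4p-3}(\cA)$ by subquotients of the groups
\[
\pi_{4p-3+2j}(\CP^{r-1})=\pi_{4p-3+2j}(S^{2r-1}),\qquad 0\leq j\leq r-1.
\]
Their stems $s=4p-2-2(r-j)$ are even and satisfy $0<s\leq4p-4$. Here $m=r-1\geq2$, so $p$-torsion would require $s\geq6p-8>4p-4$. Thus $\pi_{4p-3}(\cA)$ is finite of order prime to $p$, and the subgroup $\Z/p$ maps to zero in it.
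\end{proof}

\begin{example}
For $p>r\geq3$ we obtain a projective bundle over $S^{4p-2}$ that is fiber homotopy trivial but non-trivial as a Hamiltonian fibration. Its class has order $p$, so it survives inverting $r!$. Hence neither part of Theorem \ref{thm:unstable} holds for fiber homotopy equivalences.
\end{example}

\section{Coadjoint orbits}\label{sect:orbits}

Let $G$, $W$, $M=G/L$ and $\Lambda$ be as in Theorem \ref{thm:orbits}. Choose a maximal torus $T\subset L$, let $W_L$ be the Weyl group of $L$, and put $\chi=|W/W_L|$. The order of $\pi_1G$ divides $|W|$. So passing to the universal cover does not change $H^*(BG;\Lambda)$, and we may assume that $G=\prod G_j$ is a product of simply connected simple groups. Then $M=\prod M_j$, and each $M_j$ has positive dimension because the action has finite kernel.

Let $\fa=H_2(BT;\Lambda)=\bigoplus\fa_j$, and let $l_j$ be the rank of $\fa_j$. Let $S=H^*(BT;\Lambda)$ be the ring of polynomials on $\fa$, graded by polynomial degree. Since $|W|$ is inverted, the classical results of Borel \cite{Bo} and Chevalley give
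\[
H^*(BG;\Lambda)=S^W=\Lambda[f_1,\dots,f_l],\qquad H^*(BL;\Lambda)=S^{W_L},\qquad H^*(M;\Lambda)=S^{W_L}/(f_1,\dots,f_l).
\]
The last group is free of rank $\chi$. The degrees $d_i$ of the $f_i$ satisfy $d_i\geq2$ and $\prod d_i=|W|$.

\subsection{The Leray--Hirsch property}

Shiga and Tezuka \cite{ST} proved that orientable fibrations with fiber $M$ satisfy the Leray--Hirsch hypothesis over $\Q$, and over $\F_p$ for $p\nmid|W|$. We need coefficients in $\Lambda$, so we include a version of their Jacobian argument.

\begin{lma}\label{lma:der}
If $p\nmid|W|$, then $H^*(M;\F_p)$ has no non-zero derivation of negative degree.
\end{lma}

\begin{proof}
A negative derivation of a tensor product restricts on each factor to a sum of negative derivations of that factor, tensored with elements of the others. So we may assume that $G$ is simple. We extend scalars to $\F=\overline\F_p$.

We recall some facts on a Coxeter element $c\in W$, whose order is the Coxeter number $h$ \cite[Chapter 3]{Hum}. The degrees can be ordered so that $d_l=h$ and $d_i<h$ for $i<l$. Over $\C$, the number $\zeta=e^{2\pi i/h}$ is a simple eigenvalue of $c$, and its eigenvectors have trivial stabilizer in $W$.

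Let $I=(f_1,\dots,f_{l-1})$, and let $C\subset\fa_\F$ be the zero set of $I$. We claim that $W$ acts freely on $C\setminus0$. Invariants separate orbits, so $C\setminus 0$ is a single orbit of $\F^\times\times W$. It therefore suffices to find one point of it with trivial stabilizer.

Let $\mathcal O$ be the localization of $\Z[\zeta]$ at a prime over $p$. As $p\nmid h$, the $\zeta$-eigenspace of $c$ is a rank one direct summand of $\fa\otimes\mathcal O$. Let $v$ generate it, and let $\bar v\neq0$ be its reduction. For $i<l$ we have $f_i(v)=\zeta^{d_i}f_i(v)$, so $f_i(v)=0$ and $\bar v\in C$. The stabilizer $W'$ of $\bar v$ is normalized by $c$. Hence the idempotent that averages over $W'$ commutes with $c$, and sends $v$ to $v$ or to $0$. Reduction modulo $p$ excludes $0$. So $W'$ fixes $v$ and is trivial, which proves the claim.

It follows that $\fa_\F\to\fa_\F/W$ is \'etale along $C\setminus0$, so the Jacobian of $f_1,\dots,f_l$ does not vanish there. The ring $S_\F/IS_\F$ is a one-dimensional complete intersection and has no embedded primes. The Jacobian is therefore not a zero divisor in it. By Chevalley's theorem $S_\F^{W_L}=\F[g_1,\dots,g_l]$ is a polynomial ring. By the chain rule $J=\det(\partial f_i/\partial g_a)$ divides the Jacobian, so $J$ is not a zero divisor in $S_\F/IS_\F$ either.

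Now lift a homogeneous negative derivation of $H^*(M;\F)$ to a homogeneous derivation $D$ of $\F[g_1,\dots,g_l]$. Each $Df_i$ lies in $(f_1,\dots,f_l)$ and has degree less than $h$, so it lies in $IS_\F$. Cramer's rule applied to $Df_i=\sum_a(\partial f_i/\partial g_a)Dg_a$ gives $J\cdot Dg_a\in IS_\F$. Hence $Dg_a\in IS_\F$. Averaging over $W_L$ gives $Dg_a\in IS_\F^{W_L}$, so $D$ induces zero on $H^*(M;\F)$.
\end{proof}

Let $\mathbf M\to B=B\cA(M)$ be the universal fibration. Its base is simply connected.

\begin{lma}\label{lma:LH}
The restriction $H^*(\mathbf M;\Lambda)\to H^*(M;\Lambda)$ is onto.
\end{lma}

\begin{proof}
Put $A=H^*(M;\Lambda)$. The Serre spectral sequence has $E_2=H^*(B;\Lambda)\otimes A$. If it does not collapse, its first non-zero differential restricts to a non-zero derivation $A\to H^n(B;\Lambda)\otimes A$ that lowers the degree in $A$. The coefficients of this derivation in a basis of $A$ generate a non-zero finitely generated submodule of $H^n(B;\Lambda)$. That submodule has a quotient $\F_p$ with $p\nmid|W|$. We obtain a non-zero negative derivation of $A\otimes\F_p$, contrary to Lemma \ref{lma:der}.
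\end{proof}

Thus $H^{ev}(\mathbf M;\Lambda)$ is a free module of rank $\chi$ over the commutative ring $H^{ev}(B;\Lambda)$. Taking the trace of multiplication by a class defines a degree-preserving map
\[
\Tr:H^{ev}(\mathbf M;\Lambda)\to H^{ev}(B;\Lambda).
\]
The pullback of $\mathbf M$ to $BG$ is $BL$. A Leray--Hirsch basis pulls back to a Leray--Hirsch basis, so $\Tr$ commutes with pullback. By Galois theory of the fraction fields, the trace from $S^{W_L}$ to $S^W$ is
\[
\Tr(u)=\sum_{w\in W/W_L}w\cdot u .
\]

\subsection{A trace identity}

The key point is that each generator of $S^W$ is the trace of a \emph{decomposable} element of $S^{W_L}$.

Since $M_j$ has positive dimension, the center of the $j$-th factor of $L$ has positive dimension. So $\fa_j^{W_L}$ is a non-zero direct summand of $\fa_j$. Choose a member $v_j$ of a basis of it, and a linear form on $\fa_j$ taking the value $1$ on $v_j$. Averaging this form over $W_L$ gives $\lambda_j\in(\fa_j^*)^{W_L}$ with $\lambda_j(v_j)=1$. For $f\in S^W$, both $\lambda_j$ and the directional derivative $\partial_{v_j}f$ lie in $S^{W_L}$.

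\begin{lma}\label{lma:trace}
If $f\in S^W$ is homogeneous of degree $d$, then
\[
\sum_j l_j\Tr(\lambda_j\cdot\partial_{v_j}f)=\chi\, d\, f .
\]
\end{lma}

\begin{proof}
The endomorphism $x\mapsto\sum_{w\in W/W_L}(w\lambda_j)(x)\,wv_j$ of $\fa_j$ commutes with $W$ and has trace $\chi$. Since $\fa_j\otimes\C$ is irreducible, it is the scalar $\chi/l_j$. Invariance of $f$ gives $w(\partial_{v_j}f)=\partial_{wv_j}f$. Therefore
\[
l_j\Tr(\lambda_j\cdot\partial_{v_j}f)=l_j\sum_{w\in W/W_L}(w\lambda_j)\,\partial_{wv_j}f=\chi\,\mathcal E_jf,
\]
where $\mathcal E_j$ is the Euler vector field of $\fa_j$. Sum over $j$ and apply Euler's identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orbits}]
Let $\mathcal I\subset S^W$ and $\mathcal J\subset S^{W_L}$ be the images of $H^{ev}(B;\Lambda)$ and $H^{ev}(\mathbf M;\Lambda)$. They are graded subrings, and $\Tr(\mathcal J)\subset\mathcal I$. We show by induction on the degree that $\mathcal I=S^W$.

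Suppose that this holds in degrees less than $d$. By Lemma \ref{lma:LH}, $S^{W_L}$ has a homogeneous $S^W$-basis contained in $\mathcal J$. So $\mathcal J$ contains every element of $S^{W_L}$ of degree less than $d$.

The decomposable elements of $S^W$ of degree $d$ lie in $\mathcal I$, so it remains to consider a generator $f_i$ with $d_i=d$. As $d\geq2$, the elements $\lambda_j$ and $\partial_{v_j}f_i$ have degree less than $d$. They lie in $\mathcal J$, and so does their product. Lemma \ref{lma:trace} gives $\chi d_if_i\in\mathcal I$. Both $\chi$ and $d_i$ divide $|W|$, so $f_i\in\mathcal I$. This completes the induction.

The action $G\to\cA(M)$ factors through $\Ham(M)$, which gives the second assertion. It follows that $BG\to B\Ham(M)$ is injective on rational homology. The rational Hurewicz map of $BG$ is injective, and the last assertion follows.
\end{proof}

\begin{example}\label{ex:sp}
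Let $p$ be an odd prime and $G=Sp(p)/\{\pm1\}$. The space $M=\CP^{2p-1}$ is a coadjoint orbit of $G$, and the action factors through $PU(2p)$. A class in $H^4(BPU(2p);\Z_{(p)})$ restricts on the maximal torus to a multiple $mq$ of the form $q=\frac12\sum x_i^2$ on the hyperplane $\sum x_i=0$. This multiple must be $p$-integral on the cocharacter lattice of $PU(2p)$. On the first fundamental coweight $q$ equals $(2p-1)/4p$, so $p$ divides $m$. On the other hand $q$ restricts to a generator of $H^4(BG;\Z_{(p)})$. Hence $H^4(B\Ham(M);\Z_{(p)})\to H^4(BG;\Z_{(p)})$ is not onto.
\end{example}

\section{Discussion}\label{sect:discussion}

The strongest statement one could hope for is that $k$ and $e$ have left homotopy inverses as maps of spaces. For $r=2,3$ both maps are equivalences, by theorems of Smale and Gromov \cite{Gr}. For $r\geq4$ we can neither prove nor disprove the statement. A counterexample would show that $\Ham(\CP^{r-1})$ is not homotopy equivalent to its subgroup $PU(r)$. By Proposition \ref{prop:sharp}, a proof cannot depend only on the fiber homotopy type, as our stable retraction does.

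A left inverse to $k$ would imply that $PU(r)$-bundles with isomorphic Hamiltonian fibrations are always isomorphic. Theorem \ref{thm:unstable} proves this in the presence of a section, and over finite complexes away from the primes $p\leq r$. At those primes, Theorem \ref{thm:main} shows that the two classifying maps are stably homotopic. The unstable comparison at the primes $p\leq r$ is the remaining case.

\end{document}
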